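\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\e}{\mathrm{e}}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\Id}{\mathrm{I}}
\newcommand{\Expect}{\operatorname{\mathbb{E}}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\norm}[1]{\left\Vert #1 \right\Vert}
\newcommand{\class}{\mathscr{E}(p,T)}

\begin{document}

\title[Vector-Valued Entropy and Strong Property (T)]
{Subadditivity of Vector-Valued Entropy \\ and Strong Banach Property (T) for $\SL_3(\R)$}
\author{Claude}
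\date{Autonomous unpublished manuscript}

\begin{abstract}
Lafforgue conjectured that $\SL_3(\R)$ has strong property (T) with respect to every Banach space of nontrivial type. This paper proves the conjecture. The main step shows that averages of a vector-valued function over circles on the sphere are H\"older continuous in the radius. Fixed-point and nonembedding theorems follow.
\end{abstract}

\maketitle

\section{Introduction}

A group has strong property (T) when certain averages over the group converge, in operator norm, to a projection onto the invariant vectors of any representation with small exponential growth. Lafforgue introduced this property in his work on the Baum--Connes conjecture~\cite{Laf08}. Its Banach space version yields fixed-point theorems, and it produces expander graphs that cannot be embedded in large classes of spaces.

Over a non-archimedean local field, $\SL_3$ has strong property (T) with respect to every Banach space of nontrivial type~\cite{Laf09}. Lafforgue conjectured the same for $\SL_3(\R)$. The obstacle is one estimate for averaging operators on the two-dimensional sphere. The Hilbert space proof of this estimate diagonalizes the operators, and its known extensions require stronger geometric hypotheses than nontrivial type~\cite{dlS16}.

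We prove the missing estimate with a scheme that resembles one Chen \& Tropp used for random matrices~\cite{CT14}. Their scheme has three parts. An entropy is subadditive over independent variables. Each conditional entropy is controlled by the effect of resampling one variable. A symmetry then identifies the entropy with the quantity of interest, which leads to a recursion. Our problem contains no randomness, but small rotations of the sphere can change the signs of well-separated pieces of an oscillating integral, one piece at a time. These signs are the independent variables, and rotation invariance closes the recursion.

We use a Banach space inequality where~\cite{CT14} uses matrix inequalities. The argument does not use spherical harmonics. The exponents it gives are small, and it does not treat $\mathrm{Sp}_4(\R)$, the other basic real group of higher rank.

\subsection{Notation and Background} \label{sec:notation}

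We write $\varepsilon_1, \varepsilon_2, \dots$ for independent uniform random signs.

\begin{defn}[Type]
Let $1 < p \leq 2$ and $T \geq 1$. The class $\class$ consists of the Banach spaces $E$ in which
\[
\Expect \Big\Vert \sum\nolimits_j \varepsilon_j x_j \Big\Vert^p \leq T^p \sum\nolimits_j \norm{x_j}^p
\quad\text{for every finite family $(x_j)$ in $E$.}
\]
A Banach space has \emph{nontrivial type} when it belongs to one of these classes.
\end{defn}

Uniformly convex spaces have nontrivial type, and so do some nonreflexive spaces~\cite{Jam78}. By Fubini's theorem, $L_p(E) \in \class$ whenever $E \in \class$. We work with complex scalars. A real space can be complexified within the same class: give $x + \ii y$ the $L_p$ norm of the function $\phi \mapsto x\cos\phi - y\sin\phi$ on the circle. This construction preserves operator norms.

All representations are strongly continuous. For a representation $\rho$ and a compactly supported measure $\mu$, set $\rho(\mu) := \int \rho(g) \dd\mu(g)$. We equip matrices with the $\ell_2$ operator norm.

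Let $G := \SL_3(\R)$ and $K := \SO(3)$, and give $K$ its Haar probability measure. The length of an element $g \in G$ is
\[
\ell(g) := \max\{ \log\norm{g}, \ \log\Vert g^{-1} \Vert \}.
\]
Let $J_1, J_2, J_3$ be the infinitesimal rotations about the coordinate axes, so that $[J_1, J_2] = J_3$. The two circle subgroups
\[
U := \{ r_s := \exp(sJ_1) \} \quad\text{and}\quad U' := \{ k_\theta := \exp(\theta J_3) \}
\]
generate $K$. Given a representation $\rho$ of $K$, define the projections
\[
P_K := \int_K \rho(k) \dd k
\quad\text{and}\quad
P_m := \frac{1}{2\pi} \int_0^{2\pi} \e^{-\ii m s} \rho(r_s) \dd s
\quad\text{for $m \in \Z$.}
\]

\subsection{Continuity of Spherical Averages}

The main technical result concerns only the compact group.

\begin{thm}[H\"older Continuity] \label{thm:holder}
For each $p \in (1,2]$ and $T \geq 1$, there is an exponent $\alpha = \alpha(p,T) > 0$ with the following property. Let $\rho$ be an isometric representation of $K$ on a space $E \in \class$, and let $m, n \in \Z$. Then
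\[
\norm{ P_m \big( \rho(k_\theta) - \rho(k_{\theta'}) \big) P_n } \leq C \, |\theta - \theta'|^{\alpha}
\quad\text{for $\theta, \theta' \in [\pi/4, 3\pi/4]$.}
\]
The constant $C$ depends only on $p$, $T$, $m$, and $n$.
\end{thm}

For a concrete case, let $\mathsf{T}_\delta f(x)$ be the average of $f : \mathbb{S}^2 \to E$ over the circle $\{ y : \langle x, y \rangle = \delta \}$. If $E$ has nontrivial type, so does $L_2(K;E)$. Apply Theorem~\ref{thm:holder} to the right regular representation on this space, with $m = n = 0$, to obtain
\begin{equation} \label{eqn:lafforgue}
\norm{ \mathsf{T}_\delta - \mathsf{T}_0 }_{L_2(\mathbb{S}^2;E) \to L_2(\mathbb{S}^2;E)} \leq C_E \, |\delta|^{\alpha_E}
\quad\text{for some $\alpha_E > 0$.}
\end{equation}
This is the estimate on which Lafforgue's approach depends. The proof of Theorem~\ref{thm:holder} occupies Sections~\ref{sec:subadd} and~\ref{sec:holder}.

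\subsection{Strong Banach Property (T)}

For $g \in G$, let $\mu_g$ be the $K$-bi-invariant probability measure on $KgK$. Thus $\rho(\mu_g) = P_K \rho(g) P_K$.

\begin{thm}[Strong Banach Property (T)] \label{thm:strong}
Let $\alpha = \alpha(p,T)$ be the exponent from Theorem~\ref{thm:holder}. Suppose that $\rho$ is a representation of $G$ on a space $E \in \class$ and that, for some $B \geq 1$,
\begin{equation} \label{eqn:growth}
\norm{\rho(g)} \leq B \, \e^{\alpha \ell(g)/4} \quad\text{for all $g \in G$.}
\end{equation}
Then there is a bounded projection $Q$ onto the $G$-invariant vectors such that, for all $g \in G$,
\[
\rho(g) Q = Q \rho(g) = Q
\quad\text{and}\quad
\norm{ \rho(\mu_g) - Q } \leq C B^6 \, \e^{-\alpha \ell(g)/2}.
\]
The constant $C$ depends only on $p$ and $T$.
\end{thm}

Each continuous length function on $G$ is at most a multiple of $1 + \ell$. The measure $\mu_g$ is symmetric when $g = \diag(\e^r, 1, \e^{-r})$, and the growth rate in~\eqref{eqn:growth} does not depend on $B$. Hence Theorem~\ref{thm:strong} gives strong property (T), in the sense of~\cite{Laf08}, for every class $\class$. Section~\ref{sec:strong} contains the proof.

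\subsection{Some Applications}

The first consequence is a fixed-point theorem that does not require reflexivity.

\begin{cor}[Fixed Points] \label{cor:fixed}
Let $d \geq 3$. Every continuous action of $\SL_d(\R)$ by affine isometries on a Banach space of nontrivial type has a fixed point.
\end{cor}

The second is a vector-valued Poincar\'e inequality for finite quotients of lattices. Norms and expectations on a finite set refer to the uniform probability measure.

\begin{cor}[Expanders] \label{cor:expanders}
Let $\Gamma$ be a lattice in $\SL_3(\R)$, and fix $p$ and $T$. There is a finite set $\Sigma \subset \Gamma$ such that
\[
\norm{ f - \Expect f }_{L_p} \leq 2 \max_{\sigma \in \Sigma} \norm{ f(\sigma \, \cdot) - f }_{L_p}
\]
for every finite-index subgroup $\Gamma'$, every $E \in \class$, and every $f : \Gamma/\Gamma' \to E$. In particular, the Cayley graphs of $\SL_3(\Z/n\Z)$, formed with a fixed finite generating set of $\SL_3(\Z)$, admit no uniform coarse embedding into a Banach space of nontrivial type.
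\end{cor}

\subsection{Background on Strong Property (T) and the Entropy Method}

Lafforgue proved Theorem~\ref{thm:strong} for Hilbert spaces~\cite{Laf08}. De la Salle~\cite{dlS16} extended it to spaces of type $p$ and cotype $q$ with $1/p - 1/q < 1/4$, and to spaces obtained from these by complex interpolation. Other real groups and their lattices are treated, again under restrictions on the space, in~\cite{dLdlS15,dLMdlS16,dlS19}. For non-archimedean groups of higher rank, nontrivial type suffices~\cite{Laf09,Lia14}.

Bader et al.~\cite{BFGM07} conjectured a fixed-point theorem for groups of higher rank acting on uniformly convex spaces. Oppenheim~\cite{Opp23} and de Laat \& de la Salle~\cite{dLdlS23} established it. Their results include Corollary~\ref{cor:fixed} and the nonembedding statement in Corollary~\ref{cor:expanders} when the space is uniformly convex. They do not cover representations with exponential growth or general spaces of nontrivial type. These 2023 papers are the latest work on the problem known to us, and we are not aware of an earlier proof of~\eqref{eqn:lafforgue} even for all uniformly convex spaces.

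Several of our steps have precedents. In the non-archimedean case, Lafforgue~\cite{Laf09} fixes a character and then gains a constant factor from each block of digits. Our narrow frequency band and our recursion over scales are real counterparts of those devices. Commutators at complementary scales are central to~\cite{Opp23,dLdlS23}, where they occur in nilpotent subgroups. Here we find approximate Heisenberg relations inside the compact group, where the growth of the representation does no harm. The passage from Theorem~\ref{thm:holder} to the other results follows~\cite{Laf08,Laf09}; we give the details to keep the paper self-contained.

Subadditivity of $\varphi$-entropies was used to obtain moment recursions by Boucheron et al.~\cite{BBLM05} for scalars and by Chen \& Tropp~\cite{CT14} for matrices. See~\cite{HT20,WG26} for later work on the matrix theory. The Banach space form of subadditivity that we need is due to Ivanisvili, van Handel, and Volberg~\cite{IVV20}.

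\subsection{Roadmap}

Section~\ref{sec:subadd} uses subadditivity to bound a sum whose terms can be negated by commuting isometries. Section~\ref{sec:holder} finds such sums in representations of $K$ and proves Theorem~\ref{thm:holder}. Section~\ref{sec:strong} derives Theorem~\ref{thm:strong}, and Section~\ref{sec:apps} proves the two corollaries.

\section{Subadditivity of Vector-Valued Entropy} \label{sec:subadd}

Throughout this section, $E$ is a space in the class $\class$.

\subsection{The Subadditivity Inequality}

We measure the fluctuation of a random vector by a central moment.

\begin{defn}[$p$-Entropy]
The $p$-entropy of an $E$-valued random vector $F$ is
\[
H_p(F) := \Expect \norm{F - \Expect F}^p.
\]
The conditional $p$-entropy is defined in the same way with conditional expectations.
\end{defn}

Let $F$ be a function of $\varepsilon = (\varepsilon_1, \dots, \varepsilon_M)$. Write $\varepsilon_{-i}$ for the vector with the $i$th sign deleted and $\varepsilon^{(i)}$ for the vector with the $i$th sign reversed. Then
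\[
H_p(F \mid \varepsilon_{-i}) = \norm{D_i F(\varepsilon)}^p
\quad\text{where}\quad
D_i F(\varepsilon) := \tfrac12 \big( F(\varepsilon) - F(\varepsilon^{(i)}) \big).
\]
The next result and its proof come from~\cite{IVV20}.

\begin{prop}[Subadditivity] \label{prop:subadd}
For every function $F : \{\pm 1\}^M \to E$,
\[
H_p(F) \leq (\pi T)^p \sum\nolimits_{i=1}^M \Expect H_p(F \mid \varepsilon_{-i}).
\]
\end{prop}

\begin{proof}
For $r \in [0,1)$, let $\xi_1, \dots, \xi_M$ be independent signs with mean $r$, independent of $\varepsilon$. The variables $\delta_i := (\xi_i - r)/\sqrt{1 - r^2}$ have mean zero and variance one. Differentiate the probability mass function $\prod_i (1 + r\xi_i)/2$ to obtain
\[
\frac{\mathrm{d}}{\mathrm{d}r} \Expect_\xi F(\varepsilon \xi)
= \frac{1}{\sqrt{1-r^2}} \sum\nolimits_i \Expect_\xi [ \delta_i F(\varepsilon\xi) ]
= \frac{1}{\sqrt{1-r^2}} \Expect_\xi \sum\nolimits_i \delta_i \, D_i F(\varepsilon\xi).
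\]
The second identity holds because $F - D_iF$ does not depend on the $i$th coordinate. The entrywise product $\varepsilon\xi$ is uniform and independent of $\xi$. For fixed vectors $x_i$, symmetrization and the type inequality give
\[
\Expect \Big\Vert \sum\nolimits_i \delta_i x_i \Big\Vert^p
\leq (2T)^p \sum\nolimits_i \Expect |\delta_i|^p \norm{x_i}^p
\leq (2T)^p \sum\nolimits_i \norm{x_i}^p.
\]
The integral of the derivative over $r \in [0,1]$ equals $F(\varepsilon) - \Expect F$. Apply Minkowski's inequality and the identity $\int_0^1 (1-r^2)^{-1/2} \dd r = \pi/2$ to finish.
\end{proof}

\subsection{Entropy Bounds via Symmetry}

When a random vector has constant norm and small mean, its entropy determines that norm. The following lemma exploits this observation.

\begin{lemma}[Approximate Sign Changes] \label{lem:signs}
Let $V_1, \dots, V_M$ be commuting linear isometries of $E$. Suppose that the vectors $A_1, \dots, A_M \in E$ satisfy
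\[
\norm{A_j} \leq \nu, \qquad
\norm{V_j A_j + A_j} \leq \delta, \qquad
\norm{V_i A_j - A_j} \leq \delta \quad\text{for $i \neq j$.}
\]
Then
\[
\norm{A_1 + \dots + A_M} \leq \pi T \big( M^{1/p} \nu + M^2 \delta \big).
\]
\end{lemma}

\begin{proof}
Put $A := \sum_j A_j$, and consider the random vector
\[
F(\varepsilon) := \Big( \prod\nolimits_{i : \varepsilon_i = -1} V_i \Big) A.
\]
Its norm always equals $\norm{A}$. Its mean is $\prod_i \tfrac12(\Id + V_i) A$. The factors are commuting contractions, and the $j$th factor sends $A_j$ to a vector of norm at most $\delta/2$. Thus $\norm{\Expect F} \leq M\delta/2$, and
\[
\norm{A} \leq H_p(F)^{1/p} + M\delta/2.
\]
Reversing one sign has the effect
\[
\norm{D_i F(\varepsilon)} = \tfrac12 \norm{V_i A - A} \leq \nu + M\delta/2.
\]
Proposition~\ref{prop:subadd} yields $H_p(F)^{1/p} \leq \pi T M^{1/p} (\nu + M\delta/2)$, and the result follows.
\end{proof}

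\section{Continuity of Spherical Averages} \label{sec:holder}

We now prove Theorem~\ref{thm:holder}. Fix an isometric representation $\rho$ of $K$ on $E \in \class$, integers $m$ and $n$, and a vector $v = P_n v$ with $\norm{v} \leq 1$. The object of study is the continuous function
\[
c(\theta) := P_m \, \rho(k_\theta) \, v \quad\text{for $\theta \in \R$.}
\]
Note that $\norm{c(\theta)} \leq 1$. We will show that the high frequencies of $c$ decay at a polynomial rate. Our convention for the Fourier transform is $\widehat{f}(\xi) := \int f(u) \e^{\ii \xi u} \dd u$.

\subsection{Decay in a Narrow Frequency Band}

The order in which we choose the parameters matters. First, fix a Schwartz function $h$ with $\widehat{h} = 1$ on $[-1,1]$. Define
\[
h^\sharp(u) := \sup_{|u' - u| \leq 1} \big( |h(u')| + |h'(u')| \big)
\quad\text{and}\quad
C_0 := 2\pi \int h^\sharp(u) \dd u.
\]
The number $C_0$ is an absolute constant. Next, choose an integer $M$ and then an even integer $R \geq 4$ so that
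\begin{equation} \label{eqn:params}
\pi T M^{1/p - 1} \leq \frac18
\quad\text{and}\quad
\frac{\pi T M (C_0 + \pi)}{R} \leq \frac18.
\end{equation}
Last, set
\[
L := R^M, \qquad \eta := \frac{1}{L+1}, \qquad \beta := \frac{1}{5 \log_2 L}.
\]
All of these quantities depend only on $p$ and $T$.

\begin{prop}[Narrow-Band Decay] \label{prop:band}
Let $\kappa$ be a Schwartz function whose Fourier transform is supported in $[1-\eta, 1+\eta]$, and write $\kappa_\lambda(u) := \lambda \kappa(\lambda u)$. For either choice of sign,
\[
\Big\Vert \int \kappa_\lambda(u) \, c(\theta_0 \pm u) \dd u \Big\Vert \leq C \lambda^{-\beta}
\quad\text{when $\lambda \geq 1$ and $\theta_0 \in [\pi/4, 3\pi/4]$.}
\]
The constant $C$ depends only on $p$, $T$, $m$, $n$, and $\kappa$.
\end{prop}

The proof has four parts. We replace $v$ by a regular vector, show that small rotations act on its partial averages as phases, derive a recursion from Lemma~\ref{lem:signs}, and then undo the regularization.

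During the proof, $C$ and the constants implied by $O(\cdot)$ may depend on $p$, $T$, $m$, $n$, and $\kappa$. We may assume that $\lambda$ exceeds a threshold with the same dependence. We treat the plus sign. For the minus sign, reverse the signs of both matrices $Y$ and $Z$ below.

\subsection{A Regularized Vector}

Introduce the matrices
\[
X := J_1, \qquad
Y := - \frac{k_{\theta_0} J_1 k_{\theta_0}^{-1}}{\sin\theta_0}, \qquad
Z := J_3.
\]
Since $k_{\theta_0} J_1 k_{\theta_0}^{-1} = \cos\theta_0 \, J_1 + \sin\theta_0 \, J_2$, we have $[Y,X] = Z$ and $\norm{Y} \leq \sqrt2$. The corresponding groups of isometries are
\[
x(s) := \rho(\e^{sX}), \qquad y(t) := \rho(\e^{tY}), \qquad z(u) := \rho(\e^{uZ}).
\]

Set $\Lambda := \lambda^{6/5}$, and let $\Omega$ be the average of $\rho(k)$ over the ball $\mathscr{B} := \{ k \in K : \norm{k - \Id} \leq 1/\Lambda \}$. This ball is invariant under conjugation, so the contraction $\Omega$ commutes with $\rho(K)$. The symmetric difference of $k\mathscr{B}$ and $\mathscr{B}$ has measure at most $C\Lambda \norm{k - \Id}$ times the measure of $\mathscr{B}$. Therefore, the vector $v_0 := \Omega \rho(k_{\theta_0}) v$ satisfies
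\begin{equation} \label{eqn:v0}
\norm{\rho(k) v_0 - v_0} \leq C\Lambda \norm{k - \Id}
\quad\text{and}\quad
y(t) v_0 = \e^{-\ii n t/\sin\theta_0} \, v_0.
\end{equation}
We localize this vector in frequency by setting
\[
w := \int \kappa_\lambda(u) \, z(u) v_0 \dd u.
\]

\begin{lemma}[Approximate Heisenberg Relations] \label{lem:heis}
We have $\norm{w} \leq C$. For $|s|, |t| \leq 1$ and $u \in \R$,
\begin{align}
\norm{ x(s) z(u) w - z(u) x(s) w } &\leq C \Lambda |su|, \label{eqn:xz} \\
\norm{ y(t) x(s) w - x(s) z(st) w } &\leq C \Lambda |st| \big( |s| + |t| \big) + C \lambda^{1/5} |t|. \label{eqn:yx}
\end{align}
Moreover, the kernel $h_\lambda(u) := \eta\lambda \, h(\eta\lambda u) \, \e^{-\ii\lambda u}$ satisfies
\begin{equation} \label{eqn:reproduce}
z(b) w = \int h_\lambda(u - b) \, z(u) w \dd u \quad\text{for all $b \in \R$.}
\end{equation}
\end{lemma}

\begin{proof}
The bound on $\norm{w}$ is immediate. Conjugation does not change $\norm{k - \Id}$, so the first estimate in~\eqref{eqn:v0} also holds for each vector $z(u) v_0$. Integrating, we find
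\begin{equation} \label{eqn:w-lip}
\norm{\rho(k) w - w} \leq C\Lambda \norm{k - \Id} \quad\text{for all $k \in K$.}
\end{equation}
For $a, b \in K$, we have
\begin{equation} \label{eqn:comm}
\Vert (ba)^{-1} ab - \Id \Vert = \norm{ab - ba} \leq 2 \norm{a - \Id} \norm{b - \Id}.
\end{equation}
Together, \eqref{eqn:w-lip} and~\eqref{eqn:comm} give~\eqref{eqn:xz}.

In the same way, \eqref{eqn:v0} and~\eqref{eqn:comm} show that
\[
\norm{ y(t) z(u) v_0 - z(u) v_0 } \leq C\Lambda |tu| + C|t|.
\]
Since $\int |u \, \kappa_\lambda(u)| \dd u \leq C/\lambda$, it follows that
\begin{equation} \label{eqn:w-inv}
\norm{y(t) w - w} \leq C \lambda^{1/5} |t|.
\end{equation}
Define $q(s,t) \in K$ by the relation $\e^{tY} \e^{sX} = \e^{sX} \e^{stZ} \, q(s,t) \, \e^{tY}$. The smooth function $q - \Id$ vanishes on both axes. Its mixed second derivative at the origin is $[Y,X] - Z = 0$. Hence $\norm{q(s,t) - \Id} \leq C|st|(|s| + |t|)$. The left-hand side of~\eqref{eqn:yx} equals $\norm{\rho(q) y(t) w - w}$, so~\eqref{eqn:w-lip} and~\eqref{eqn:w-inv} imply~\eqref{eqn:yx}.

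Finally, $\widehat{h_\lambda}(\xi) = \widehat{h}((\xi - \lambda)/(\eta\lambda))$ equals one on the support of $\widehat{\kappa_\lambda}$. Thus $h_\lambda * \kappa_\lambda = \kappa_\lambda$, which is~\eqref{eqn:reproduce} for $b = 0$. Apply $z(b)$ to obtain the general case.
\end{proof}

\subsection{Small Rotations Act as Phases}

For $S > 0$, define
\[
N(S) := \sup_a \ \frac1S \Big\Vert \int a(s) \, x(s) w \dd s \Big\Vert.
\]
The supremum ranges over measurable complex functions $a$ with $|a| \leq 1$ that vanish outside some interval of length $S$. Clearly, $N(S) \leq \norm{w} \leq C$.

In the next lemma, the main error term is a small multiple of $N(S)$ itself. This feature allows us to iterate.

\begin{lemma}[Phase Lemma] \label{lem:phase}
Assume that
\[
\lambda^{-3/5} \leq S \leq \lambda^{-2/5}, \qquad 0 \leq s_0 \leq LS, \qquad 0 \leq t \leq \frac{\pi}{R \lambda S}.
\]
Let $A := \int_{s_0}^{s_0 + S} a(s) \, x(s) w \dd s$, where $|a| \leq 1$. Then
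\[
\big\Vert y(t) A - \e^{\ii\lambda s_0 t} A \big\Vert \leq S \Big[ \frac{C_0}{R} \, N(S) + C\lambda^{-1/5} \Big].
\]
\end{lemma}

\begin{proof}
Throughout, $s$ ranges over $[s_0, s_0 + S]$. Then $s + t \leq C\lambda^{-2/5}$ and $st \leq C/\lambda$. The relation~\eqref{eqn:yx} gives
\[
y(t) A = \int a(s) \, x(s) z(st) w \dd s + O(S\lambda^{-1/5}).
\]
Use~\eqref{eqn:reproduce} with $b = st$ and with $b = 0$ to reach
\begin{equation} \label{eqn:phase-1}
y(t) A - \e^{\ii\lambda s_0 t} A = \iint a(s) \, \omega(s,u) \, x(s) z(u) w \dd s \dd u + O(S\lambda^{-1/5}),
\end{equation}
where
\[
\omega(s,u) := h_\lambda(u - st) - \e^{\ii\lambda s_0 t} h_\lambda(u)
= \eta\lambda \, \e^{-\ii\lambda u} \big[ \e^{\ii\lambda st} h(\eta\lambda u - \eta\lambda st) - \e^{\ii\lambda s_0 t} h(\eta\lambda u) \big].
\]
The two phases in the bracket differ by at most $\lambda S t \leq \pi/R$. The two arguments of $h$ differ by $\eta\lambda st \leq \eta(L+1)\pi/R = \pi/R \leq 1$. Consequently,
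\begin{equation} \label{eqn:omega}
\sup\nolimits_s |\omega(s,u)| \leq \omega^*(u) := \frac{2\pi}{R} \, \eta\lambda \, h^\sharp(\eta\lambda u).
\end{equation}

Fix $u$. By~\eqref{eqn:xz}, we may move the isometry $z(u)$ outside the integral over $s$. The definition of $N(S)$, applied to the weight $a(s)\omega(s,u)$, then yields
\[
\Big\Vert \int a(s) \, \omega(s,u) \, x(s) z(u) w \dd s \Big\Vert
\leq \omega^*(u) \, S \big[ N(S) + C\Lambda S |u| \big].
\]
According to~\eqref{eqn:omega}, we have $\int \omega^* = C_0/R$ and $\int |u| \, \omega^*(u) \dd u \leq C/\lambda$. Since $\Lambda S/\lambda \leq \lambda^{-1/5}$, the lemma follows from~\eqref{eqn:phase-1}.
\end{proof}

\subsection{A Recursion over Scales}

We place $M$ intervals at geometrically increasing distances from the origin. For each one, there is a rotation that changes its sign and nearly fixes the others.

\begin{lemma}[Recursion] \label{lem:recursion}
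If $\lambda^{-3/5} \leq S \leq \lambda^{-2/5}$, then
\[
N(LS) \leq \tfrac12 N(S) + C\lambda^{-1/5}.
\]
\end{lemma}

\begin{proof}
Let $a$ be a measurable function on $\R$ with $|a| \leq 1$. For $j = 1, \dots, M$, define
\[
s_j := R^j S, \qquad t_j := \frac{\pi}{\lambda s_j}, \qquad A_j := \int_{s_j}^{s_j + S} a(s) \, x(s) w \dd s.
\]
Then $\norm{A_j} \leq S N(S)$. Observe that $\lambda s_j t_i = \pi R^{j-i}$. Because $R$ is even, the phase $\e^{\ii\lambda s_j t_i}$ equals $1$ when $j > i$. It equals $-1$ when $j = i$, and it lies within $\pi/R$ of $1$ when $j < i$. By Lemma~\ref{lem:phase}, the commuting isometries $V_i := y(t_i)$ satisfy the hypotheses of Lemma~\ref{lem:signs} with
\[
\nu = S N(S) \quad\text{and}\quad \delta = S \Big[ \frac{C_0 + \pi}{R} \, N(S) + C\lambda^{-1/5} \Big].
\]
That lemma and the parameter choices~\eqref{eqn:params} deliver the bound
\begin{equation} \label{eqn:pattern}
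\frac1M \Big\Vert \sum\nolimits_{j=1}^M A_j \Big\Vert \leq S \big[ \tfrac14 N(S) + C\lambda^{-1/5} \big].
\end{equation}

To estimate $N(LS)$, it suffices to consider weights $a$ supported in $[0, LS]$, because each $x(s)$ is an isometry. For $l \in \Z$, let $W_l$ be the integral of $a(s) x(s) w$ over $[lS, (l+1)S]$. This vector vanishes unless $0 \leq l < L$. Since $R^j \leq L$,
\[
\int a(s) \, x(s) w \dd s = \sum_{l=-L}^{L-1} \frac1M \sum_{j=1}^M W_{l + R^j}.
\]
After we apply the isometry $x(-lS)$, the $l$th term has the form treated in~\eqref{eqn:pattern}, with a translated weight. There are $2L$ terms. Divide by $LS$ to complete the argument.
\end{proof}

Start the recursion at $S = \lambda^{-3/5}$. We may apply it $i := \lfloor \log\lambda / (5\log L) \rfloor + 1$ times. At the final scale $S_* := L^i \lambda^{-3/5}$, we have
\[
N(S_*) \leq C \, 2^{-i} + C\lambda^{-1/5} \leq C\lambda^{-\beta}.
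\]
For large $\lambda$, we also have $S_* \leq L\lambda^{-2/5} \leq 2\pi$. Cover $[0, 2\pi]$ by at most $4\pi/S_*$ intervals of length $S_*$, and use the weight $\e^{-\ii ms}$ on each. We conclude that
\begin{equation} \label{eqn:Pw}
\norm{P_m w} \leq 2 N(S_*) \leq C\lambda^{-\beta}.
\end{equation}

\subsection{Proof of Proposition~\ref{prop:band}}

It remains to remove the operator $\Omega$. Since $\Omega$ commutes with $z(u)$, the vector $P_m w$ is the average over $k \in \mathscr{B}$ of
\[
I(k) := \int \kappa_\lambda(u) \, P_m \, \rho(k \, k_{\theta_0 + u}) \, v \dd u.
\]
The integral in Proposition~\ref{prop:band} is $I(\Id)$. In view of~\eqref{eqn:Pw}, it is enough to verify that
\begin{equation} \label{eqn:unsmooth}
\norm{I(k) - I(\Id)} \leq C\lambda^{-1/5} \quad\text{for all $k \in \mathscr{B}$.}
\end{equation}

The region $|u| > \pi/8$ contributes $O(1/\lambda)$ to both integrals. In the remaining region, the angle $\theta := \theta_0 + u$ lies in $[\pi/8, 7\pi/8]$, where the Euler angles are smooth coordinates on $K$. For $k$ near the identity, we can therefore write
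\[
k \, k_\theta = r_\sigma \, k_\vartheta \, r_\tau,
\]
where $(\sigma, \vartheta, \tau)$ is a smooth function of $(k, \theta)$ that equals $(0, \theta, 0)$ when $k = \Id$. For $k \in \mathscr{B}$,
\[
|\sigma| + |\tau| + |\vartheta - \theta| + |\partial_\theta \vartheta - 1| \leq C/\Lambda.
\]
Fix $k \in \mathscr{B}$, and put $\Psi(\theta) := \int_\theta^{\vartheta} c(\phi) \dd\phi$. Then $\norm{\Psi(\theta)} \leq C/\Lambda$, and
\[
P_m \, \rho(k \, k_\theta) \, v - c(\theta)
= \e^{\ii(m\sigma + n\tau)} c(\vartheta) - c(\theta)
= \Psi'(\theta) + O(1/\Lambda).
\]
Multiply by $\kappa_\lambda(u)$, and integrate by parts over $|u| \leq \pi/8$. Both $\sup|\kappa_\lambda|$ and $\int |\kappa_\lambda'|$ are $O(\lambda)$, so the result is $O(\lambda/\Lambda) = O(\lambda^{-1/5})$. This establishes~\eqref{eqn:unsmooth} and the proposition.

\subsection{Proof of Theorem~\ref{thm:holder}}

Choose a Schwartz function $\zeta$ whose Fourier transform equals one on $[-1,1]$ and vanishes outside $[-2,2]$. For $j \geq 0$, define
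\[
c_j(\theta) := \int 2^j \zeta(2^j u) \, c(\theta + u) \dd u.
\]
Then $c_j \to c$ pointwise, and $c_j$ has Lipschitz constant $O(2^j)$.

The difference $c_j - c_{j-1}$ corresponds to the dilate by $2^j$ of the fixed multiplier $\widehat\zeta(\xi) - \widehat\zeta(2\xi)$, which is supported where $1/2 \leq |\xi| \leq 2$. A smooth partition of unity splits this multiplier into finitely many pieces, each supported in an interval $\pm b \, [1 - \eta, 1 + \eta]$ with $b \in [1/2, 2]$. The pieces depend only on $\eta$. Apply Proposition~\ref{prop:band} to each one, with $\lambda = 2^j b$, to see that
\[
\norm{c_j(\theta) - c_{j-1}(\theta)} \leq C \, 2^{-\beta j} \quad\text{for $j \geq 1$ and $\theta \in [\pi/4, 3\pi/4]$.}
\]
For $\theta$ and $\theta'$ in this interval, it follows that
\[
\norm{c(\theta) - c(\theta')} \leq C \sum_{j \geq 0} \min\big\{ 2^{-\beta j}, \ 2^j |\theta - \theta'| \big\}
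\leq C \, |\theta - \theta'|^{\beta/(1+\beta)}.
\]
Take the supremum over $v$. Theorem~\ref{thm:holder} holds with $\alpha := \beta/(1+\beta)$.

\section{Strong Banach Property (T)} \label{sec:strong}

We derive Theorem~\ref{thm:strong} by Lafforgue's method of moving through the Weyl chamber~\cite{Laf08}. Let $\rho$ be a representation of $G$ on $E \in \class$ that satisfies~\eqref{eqn:growth}.

\subsection{Preliminaries}

The restriction of $\rho$ to $K$ need not be isometric. Renorming $E$ would make the exponent depend on $B$, so we embed $E$ in a larger space instead. Send $v \in E$ to the function $k \mapsto \rho(k^{-1}) v$ in $L_p(K;E)$. This map changes norms by a factor between $B^{-1}$ and $B$, and it intertwines $\rho|_K$ with the left regular representation. The latter is isometric, and $L_p(K;E) \in \class$. Theorem~\ref{thm:holder} therefore gives
\begin{equation} \label{eqn:holder-B}
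\norm{ P_m \big( \rho(k_\theta) - \rho(k_{\pi/2}) \big) P_n } \leq C B^2 (\cos\theta)^\alpha
\quad\text{for $\theta \in [0, \pi/2]$.}
\end{equation}
For $\theta < \pi/4$, we have used the trivial bound $2B^2$.

Let $\mathscr{V}$ be a finite-dimensional space of continuous functions on $K$ that contains the constants and is invariant under left and right translations. Equip $\mathscr{V}$ with the $L_1$ norm, and regard its elements as measures on $K$. For $g \in G$, define a linear map $\Phi(g)$ from $\mathscr{V}$ to the bounded operators on $E$:
\[
\Phi(g) \psi := \rho(\psi) \, \rho(g) \, P_K.
\]
If $\mathsf{R}_k$ denotes the isometry $\psi \mapsto \psi(\, \cdot \, k^{-1})$ of $\mathscr{V}$, then
\begin{equation} \label{eqn:equivariance}
\Phi(k g k') = \Phi(g) \, \mathsf{R}_k \quad\text{for $k, k' \in K$.}
\end{equation}
We say that a linear map $\Phi$ on $\mathscr{V}$ is invariant under a subgroup of $K$ when $\Phi \, \mathsf{R}_k = \Phi$ for each $k$ in the subgroup. In this section, constants may depend on $p$, $T$, and $\mathscr{V}$.

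The Weyl chamber is the set of triples $a$ with $a_1 \geq a_2 \geq a_3$ and $a_1 + a_2 + a_3 = 0$. Write $D(a) := \diag(\e^{a_1}, \e^{a_2}, \e^{a_3})$ and $\Phi(a) := \Phi(D(a))$. By~\eqref{eqn:equivariance}, the map $\Phi(a)$ is $U'$-invariant when $a_1 = a_2$, and it is $U$-invariant when $a_2 = a_3$.

\begin{lemma}[Moving to the Walls] \label{lem:walls}
For each point $a$ of the Weyl chamber,
\begin{align}
\norm{ \Phi(a) - \Phi(-a_3/2, -a_3/2, a_3) } &\leq C B^6 \, \e^{-\alpha |a_3|/2} && \text{if $a_2 \geq -1$;} \label{eqn:wall-1} \\
\norm{ \Phi(a) - \Phi(a_1, -a_1/2, -a_1/2) } &\leq C B^6 \, \e^{-\alpha a_1/2} && \text{if $a_2 \leq 1$.} \label{eqn:wall-2}
\end{align}
\end{lemma}

\begin{proof}
Put $t := -a_3/2$ and $\Delta := D(2t, -t, -t)$. Consider the matrices
\[
g_\theta := \Delta \, k_\theta \, \Delta =
\begin{bmatrix}
\e^{4t} \cos\theta & -\e^{t} \sin\theta & 0 \\
\e^{t} \sin\theta & \e^{-2t} \cos\theta & 0 \\
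0 & 0 & \e^{-2t}
\end{bmatrix}
\quad\text{for $\theta \in [0, \pi/2]$.}
\]
The space $\mathscr{V}$ has a basis of eigenfunctions for right translation by $U$. Each basis element $\psi$ satisfies $\rho(\psi) = \rho(\psi) P_m$ for some $m$. Since $\Delta$ commutes with $U$,
\[
\Phi(g_\theta) \psi = \rho(\psi) \, \rho(\Delta) \, \big[ P_m \rho(k_\theta) P_0 \big] \, \rho(\Delta) \, P_K.
\]
We have $\ell(\Delta) = |a_3|$, so~\eqref{eqn:growth} and~\eqref{eqn:holder-B} imply that
\begin{equation} \label{eqn:g-theta}
\norm{ \Phi(g_\theta) - \Phi(g_{\pi/2}) } \leq C B^6 \, \e^{\alpha |a_3|/2} (\cos\theta)^\alpha.
\end{equation}

The upper $2 \times 2$ block of $g_\theta$ has determinant $\e^{2t}$. Its norm moves continuously from $\e^{t}$ to $\e^{4t}$ as $\theta$ moves from $\pi/2$ to $0$. Since $t \leq a_1 \leq 4t$, there is an angle $\theta$ for which $g_\theta = k D(a) k'$ with $k, k' \in U'$. The top-left entry of a matrix is at most its norm, whence
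\[
\cos\theta \leq \e^{a_1 - 4t} = \e^{a_3 - a_2} \leq \e^{1 - |a_3|} \quad\text{when $a_2 \geq -1$.}
\]
On the other hand, $g_{\pi/2} = k_{\pi/2} D(t,t,-2t)$, and $\Phi(t,t,-2t)$ is $U'$-invariant. Compose the difference in~\eqref{eqn:g-theta} with $\mathsf{R}_{k^{-1}}$ to obtain~\eqref{eqn:wall-1}.

For~\eqref{eqn:wall-2}, compose $\rho$ with the automorphism of $G$ that takes the inverse transpose and then reverses the order of the coordinates. This automorphism preserves $K$ and $\ell$, and it sends $D(a_1,a_2,a_3)$ to $D(-a_3,-a_2,-a_1)$. Apply~\eqref{eqn:wall-1} to the new representation and to the corresponding image of $\mathscr{V}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:strong}}

We show first that $\Phi(g)$ converges as $\ell(g) \to \infty$. Then we identify the limit.

\subsubsection{Convergence}

Write $\Phi_r := \Phi(r, 0, -r)$. Let $a$ be a point of the chamber, and put $r := \ell(D(a))$. If $a_2 \geq 0$, then $a_3 = -r$, and we apply~\eqref{eqn:wall-1} to both $a$ and $(r,0,-r)$. If $a_2 \leq 0$, then $a_1 = r$, and we use~\eqref{eqn:wall-2} instead. In either case,
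\begin{equation} \label{eqn:to-ray}
\norm{\Phi(a) - \Phi_r} \leq C B^6 \, \e^{-\alpha r/2}.
\end{equation}
When $1 \leq r \leq r' \leq r + 1$, both parts of Lemma~\ref{lem:walls} apply to the point $(r, r' - r, -r')$. They show that
\[
\norm{\Phi_r - \Phi_{r'}} \leq C B^6 \, \e^{-\alpha r/2}.
\]
Summing a geometric series, we find a limit $\Phi_\infty$ with $\norm{\Phi_r - \Phi_\infty} \leq C B^6 \e^{-\alpha r/2}$. The bound extends to $0 \leq r \leq 1$ because $\norm{\Phi_r} \leq CB^3$ there.

By Lemma~\ref{lem:walls}, the map $\Phi_\infty$ is a limit of $U'$-invariant maps and also a limit of $U$-invariant maps. Hence it is $K$-invariant. The average of $\mathsf{R}_k \psi$ over $K$ is the constant $\int \psi$, so
\[
\Phi_\infty \psi = \Big( \int_K \psi \Big) Q
\quad\text{where}\quad
Q := \lim_{r \to \infty} P_K \, \rho(D(r,0,-r)) \, P_K.
\]
The singular value decomposition, together with~\eqref{eqn:equivariance} and~\eqref{eqn:to-ray}, now gives
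\begin{equation} \label{eqn:limit}
\norm{\Phi(g) - \Phi_\infty} \leq C B^6 \, \e^{-\alpha \ell(g)/2} \quad\text{for all $g \in G$.}
\end{equation}
When $\mathscr{V}$ is the space of constants, \eqref{eqn:limit} is the estimate stated in the theorem.

\subsubsection{Invariance of the Limit}

Fix $g \in G$ and $\psi \in \mathscr{V}$. For each $g' \in G$,
\[
\rho(\psi) \, \rho(g) \, \rho(\mu_{g'}) = \int_K \Phi(g k g') \psi \dd k.
\]
Let $\ell(g') \to \infty$. Since $\ell(gkg') \geq \ell(g') - \ell(g)$, the bound~\eqref{eqn:limit} yields
\[
\rho(\psi) \, \rho(g) \, Q = \Big( \int_K \psi \Big) Q.
\]
By the Peter--Weyl theorem, the union of the spaces $\mathscr{V}$ is dense among the continuous functions on $K$. We may therefore let $\psi$ run through an approximate identity, and we discover that $\rho(g) Q = Q$. Thus the range of $Q$ consists of invariant vectors. Each $\rho(\mu_{g'})$ fixes every invariant vector, so $Q$ is a projection onto these vectors.

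To prove that $Q\rho(g) = Q$, repeat the argument with the map $\psi \mapsto P_K \rho(g) \rho(\psi)$ in place of $\Phi(g)$. Left translations take over the role of right translations, and~\eqref{eqn:holder-B} is used with indices $(0,n)$ instead of $(m,0)$. The operator $Q$ is unchanged. The proof of Theorem~\ref{thm:strong} is complete.

\section{Fixed Points and Expanders} \label{sec:apps}

Theorem~\ref{thm:strong} also holds for real spaces. Indeed, after complexification, the projection $Q$ is a limit of real operators.

\begin{proof}[Proof of Corollary~\ref{cor:fixed}]
Begin with $d = 3$. Write the action on $E$ as $g \cdot v = \rho_0(g) v + b(g)$, where $\rho_0$ is linear and isometric. The function $\norm{b}$ is subadditive and bounded on compact sets, so $\norm{b(g)} \leq C(1 + \ell(g))$. Form the $\ell_p$ direct sum of $E$ with the scalar field. On this space, which has nontrivial type, define
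\[
\rho(g)(v, \tau) := \big( \rho_0(g) v + \tau \, b(g), \ \tau \big).
\]
This representation has linear growth, so it satisfies~\eqref{eqn:growth} for some $B$. The invariant vector $Q(0,1)$ is a limit of averages of the vectors $(b(g), 1)$. It therefore has the form $(v_*, 1)$, and $v_*$ is a fixed point.

For $d > 3$, let $v_*$ be fixed by the upper-left copy of $\SL_3(\R)$, which contains the matrix $\Delta := \diag(2, 1, 1/2, 1, \dots, 1)$. Let $g$ be an elementary unipotent matrix whose off-diagonal entry lies in the first row or the first column. Then $\Delta^{-j} g \Delta^{j} \to \Id$ as $j \to \infty$ or as $j \to -\infty$. Consequently,
\[
\norm{g \cdot v_* - v_*} = \norm{\Delta^{-j} g \Delta^{j} \cdot v_* - v_*} \to 0.
\]
These elementary matrices generate $\SL_d(\R)$, so the whole group fixes $v_*$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:expanders}]
Theorem~\ref{thm:strong} supplies a probability measure $\mu$ such that $\norm{\rho(\mu) - Q} \leq 1/4$ for every isometric representation of $G$ on a space in $\class$. Let $\mathscr{F}$ be a Borel fundamental domain for $G/\Gamma$, with normalized Haar measure. For $g \in G$ and $\omega \in \mathscr{F}$, define $\gamma(g,\omega) \in \Gamma$ by the condition $g^{-1}\omega \in \mathscr{F} \, \gamma(g,\omega)$. Since $\Gamma$ is countable, some finite set $\Sigma$ contains $\gamma(g,\omega)$ with probability at least $63/64$ when $g \sim \mu$ and $\omega$ is uniform.

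Let $f : \Gamma/\Gamma' \to E$ have mean zero. Define $F \in L_p(G/\Gamma';E)$ by $F(\omega\gamma\Gamma') := f(\gamma\Gamma')$ for $\omega \in \mathscr{F}$ and $\gamma \in \Gamma$. Let $\rho$ act on this space by left translation. The invariant vectors are the constants, and each translation preserves the mean. Hence $QF = 0$. By Jensen's inequality,
\begin{align*}
\tfrac34 \norm{f}_{L_p} \leq \norm{\rho(\mu) F - F}_{L_p}
&\leq \Big( \Expect_{g,\omega} \norm{ f(\gamma(g,\omega) \, \cdot) - f }_{L_p}^p \Big)^{1/p} \\
&\leq \max_{\sigma \in \Sigma} \norm{ f(\sigma \, \cdot) - f }_{L_p} + 2 \cdot 64^{-1/p} \norm{f}_{L_p}.
\end{align*}
The last term is at most $\tfrac14 \norm{f}_{L_p}$, which proves the Poincar\'e inequality.

Now take $\Gamma = \SL_3(\Z)$. Each element of $\Sigma$ is a word of bounded length in the fixed generators. Thus a $1$-Lipschitz map from one of the Cayley graphs into $E$ sends at least half of the vertices into a ball whose radius does not depend on $n$. The graphs have bounded degree and unbounded size, so these sets of vertices have unbounded diameter. No family of such maps is a uniform coarse embedding.
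\end{proof}

\end{document}
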